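\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Failure of Courant's theorem]{Failure of Courant's nodal domain theorem\\ for metrics of low regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any compact manifold of dimension $n\geq3$, we show that Courant's nodal domain theorem fails for metrics that are not Lipschitz. For each $k\geq2$ there is a metric, H\"older continuous with every exponent less than~$1$, whose $k$-th eigenfunction has $2k-2$ nodal domains. This is the largest number allowed by a theorem of Alessandrini. For bounded measurable metrics there is no bound in terms of~$k$ at all: the second eigenfunction can have any number $N\geq2$ of nodal domains. These results settle the cases left open by Alessandrini's 1998 work on Courant's theorem.
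\end{abstract}

\maketitle

\section{Introduction}

Let $\cM$ be a compact connected smooth manifold of dimension~$n$. If it has a boundary, we impose either Dirichlet or Neumann conditions. By a \emph{bounded metric} we mean a measurable Riemannian metric~$g$ such that $C^{-1}g_0\leq g\leq Cg_0$ for some smooth metric~$g_0$ and some constant~$C$. Its Laplacian, defined by the form $\int|\nabla u|^2\,dv_g$, has eigenvalues
\[
\lambda_1<\lambda_2\leq\lambda_3\leq\cdots,
\]
and its eigenfunctions are continuous by the De Giorgi--Nash theorem. In coordinates they solve a uniformly elliptic equation $-\Div(A\nabla u)=\lambda\rho u$. The \emph{nodal domains} of~$u$ are the connected components of $\{u\neq0\}$, and we write $\#(u)$ for their number.

Courant's theorem \cite[VI.6]{CH} states that $\#(u)\leq k$ for every eigenfunction~$u$ of the eigenvalue~$\lambda_k$. Its proof has two parts. The first is variational and works for all bounded metrics: if $\lambda_{k-1}<\lambda_k$ and $\lambda_k$ has multiplicity~$r$, then
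\begin{equation}\label{E.weak}
\#(u)\leq k+r-1\,.
\end{equation}
The second removes the multiplicity by unique continuation, which holds for Lipschitz metrics~\cite{AKS}. In dimension $n\geq3$, unique continuation fails for H\"older coefficients, by examples of Pli\'s~\cite{Plis} and Miller~\cite{Miller} that were refined by Mandache~\cite{Man} and Filonov~\cite{Fil}.

Whether the theorem survives the failure of its proof was investigated by Alessandrini~\cite{Ale}. He showed that in dimension~$2$ it holds for all bounded measurable coefficients. In higher dimensions he obtained, for H\"older coefficients and $k\geq2$, the weaker bound
\begin{equation}\label{E.Ale}
\#(u)\leq 2k-2\,.
\end{equation}
This leaves two questions open when $n\geq3$. Does Courant's bound hold for H\"older coefficients? And does any bound depending only on~$k$ hold for bounded measurable ones? To our knowledge, no counterexample to Courant's bound was known in either class.

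We answer both questions in the negative. For bounded metrics, the nodal count is already unbounded at the second eigenvalue:

\begin{theorem}\label{T.bounded}
Let $n\geq3$. For every integer $N\geq2$ there is a bounded metric on~$\cM$ for which $\lambda_2$ has an eigenfunction with exactly~$N$ nodal domains.

More generally, if $k\geq2$ and $N\geq2k-2$, there is a bounded metric on~$\cM$ for which $\lambda_{k-1}<\lambda_k$, the multiplicity of~$\lambda_k$ is $N-k+1$, and one of its eigenfunctions has exactly~$N$ nodal domains.
\end{theorem}

Thus \eqref{E.weak} is attained whenever $r\geq k-1$. For H\"older metrics, Courant's bound fails for every $k\geq3$, and \eqref{E.Ale} is optimal:

\begin{theorem}\label{T.Holder}
Let $n\geq3$ and $k\geq2$. There is a metric on~$\cM$, of class $C^\alpha$ for every $\alpha<1$, for which $\lambda_{k-1}<\lambda_k$ and $\lambda_k$ has an eigenfunction with exactly $2k-2$ nodal domains.
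\end{theorem}

Theorem~\ref{T.bounded} rests on a quantitative version of the lakes of Wada. We construct any number of disjoint domains, each carrying a function whose flux through the boundary is one and the same measure:

\begin{theorem}\label{T.lakes}
For every $N\geq2$ there are a measurable, symmetric, uniformly elliptic matrix field~$A$ on~$\RR^3$, a probability measure~$\mu$, and nonnegative Lipschitz functions $u_1,\dots,u_N$ supported in $[0,1]^3$, such that:
\begin{enumerate}
\item The sets $D_i:=\{u_i>0\}$ are connected, pairwise disjoint, and do not meet the support of~$\mu$.
\item Each $D_i$ contains a closed cube $\Omega_i$ such that $u_i$ equals a constant $U>0$ on $\pd\Omega_i$ and $u_i\geq U$ in~$\Omega_i$.
\item There are bounded functions $F_i\geq0$, supported in $\Omega_i$, with
\[
-\Div(A\nabla u_i)=F_i-\mu\quad\text{in }\RR^3\,.
\]
\end{enumerate}
\end{theorem}

It follows that the elliptic measures of the domains $D_i$ are all comparable to one another (Remark~\ref{R.Tsirelson}). For the Laplacian this is impossible with three domains, by Tsirelson's theorem on triple points~\cite{Tsi,TV}. Hence that theorem does not extend to uniformly elliptic operators.

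To turn such functions into low eigenfunctions we use the method of Enciso, Pistoia and Provenzano~\cite{EPP}, who built on~\cite{CdV,EPS} to disprove Courant-type bounds for the Dirichlet-to-Neumann map. They choose the nodal geometry in advance on a model region, make this region thin so that it has few low modes, and multiply the metric by a small constant elsewhere. Both devices appear below. They conclude by passing to a limit and applying Thom's isotopy theorem. That is not possible here, because we need multiple eigenvalues and eigenfunctions that vanish on open sets, and neither survives a perturbation. We use an exact conformal change of metric instead.

The other ingredients also have precedents. Theorem~\ref{T.Holder} uses the construction of Miller and Mandache, and Filonov was the first to obtain compactly supported eigenfunctions from examples of this kind. What we add is control of the nodal domains and of the position of the eigenvalue in the spectrum. In Theorem~\ref{T.lakes} we choose a function and its flux first and the coefficients afterwards, as David and Mayboroda~\cite{DM} did for a planar Cantor set. Partitions of Wada type with bounded geometry were used by Rickman~\cite{Rick} and by Drasin and Pankka~\cite{DP} to construct quasiregular maps omitting many points. Disjointly supported functions with a common Riesz measure occur in the related work of Eremenko and Lewis~\cite{EL}.

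Our eigenvalues are multiple, as they must be by~\eqref{E.weak}. The ellipticity ratio in Theorem~\ref{T.bounded} grows with~$N$. This is also unavoidable, since for a fixed ratio the Faber--Krahn inequality and the min-max principle give $\#(u)\leq Ck$. We do not decide whether \eqref{E.Ale} holds for metrics that are merely continuous.

The bounds \eqref{E.weak} and \eqref{E.Ale} recur wherever unique continuation is false or unknown. The first holds for graphs~\cite{DGLS}, for positivity preserving forms~\cite{KS} and for sub-Laplacians~\cite{EsL}. The second holds for the $p$-Laplacian~\cite{DR}; see~\cite{Bob} for recent work. Star graphs attain~\eqref{E.weak} with $k=2$, and Theorem~\ref{T.bounded} can be read as saying that a uniformly elliptic operator can imitate a star graph exactly.

Section~\ref{S.proof} contains the proofs of Theorems~\ref{T.bounded} and~\ref{T.Holder}. They rely on Theorem~\ref{T.lakes} and Proposition~\ref{P.Miller}, which are proved in Sections~\ref{S.lakes} and~\ref{S.Miller}. Appendix~\ref{A.lemmas} collects two elementary lemmas, and Appendix~\ref{A.upper} recalls the proofs of \eqref{E.weak} and~\eqref{E.Ale}.

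\section{Proof of Theorems~\ref{T.bounded} and~\ref{T.Holder}}\label{S.proof}

The plan is as follows. We first build $N$ functions, one on each future nodal domain, whose differences solve a Schr\"odinger equation. The potential lives on one region inside each domain. By penalizing the metric we make the potential so weak that the operator has at most $N$ nonpositive eigenvalues. The differences account for $N-k+1$ of these, which leaves only $k-1$ negative ones. A conformal change then converts the potential into an eigenvalue without affecting this count or the nodal domains.

Fix $k\geq2$ and $N\geq2k-2$. Split $\{1,\dots,N\}$ into sets $I_1,\dots,I_{k-1}$ with at least two elements each, and take open balls $B_1,\dots,B_{k-1}$ with disjoint closures in the interior of~$\cM$. In the first two steps we construct a bounded metric~$g$ that is smooth outside these balls, a bounded function~$V$, nonnegative Lipschitz functions $v_1,\dots,v_N$, and disjoint connected Lipschitz domains $\Omega_1,\dots,\Omega_N$ in $\bigcup_l B_l$, with the following properties:
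\begin{itemize}
\item[(a)] The sets $\{v_i>0\}$ are nonempty, connected and pairwise disjoint. If $i\in I_l$, then $v_i$ has compact support in~$B_l$.
\item[(b)] If $i,j\in I_l$, then $(\Delta_g+V)(v_i-v_j)=0$ weakly in~$\cM$.
\item[(c)] $V=0$ outside $\Omega:=\bigcup_i\Omega_i$, and $\sup_{\Omega_i}V$ is smaller than the first nonzero Neumann eigenvalue of $(\Omega_i,g)$.
\end{itemize}

We will use two standard facts. First, write $\TT:=\RR/2\pi\ZZ$. For $d<n$, the manifold $\RR^{n-d}\times\TT^d$ embeds in any $n$-ball, because $\TT^d$ embeds in $\RR^{d+1}$ as a hypersurface. Second, as $n\geq3$, a positive definite matrix field $\mathbf A$ determines the metric
\begin{equation}\label{E.metric}
g=(\det\mathbf A)^{\frac1{n-2}}\mathbf A^{-1},\qquad\text{for which}\quad|\nabla u|_g^2\,dv_g=\mathbf A\nabla u\cdot\nabla u\,dx\,.
\end{equation}

\subsection*{Step 1: The penalized bounded metric}
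For each $l$, apply Theorem~\ref{T.lakes} with $|I_l|$ functions, which we index by~$I_l$. Regard them as functions on $\RR^3\times\TT^{n-3}$ that do not depend on the second factor, and embed this manifold in~$B_l$. We keep the name $\Omega_i$ for $\Omega_i\times\TT^{n-3}$. On each copy of $[-1,2]^3\times\TT^{n-3}$, let $g_1$ be the metric given by \eqref{E.metric} with $\mathbf A=A\oplus I$. On the rest of~$\cM$, let $g_1$ be the restriction of a smooth metric.

For small $\ep>0$, set
\[
g:=\begin{cases}g_1&\text{in }\Omega,\\ \ep^2g_1&\text{elsewhere},\end{cases}
\qquad
v_i:=\begin{cases}U+\ep^{n-2}(u_i-U)&\text{in }\Omega_i,\\ u_i&\text{elsewhere},\end{cases}
\]
where $U$ is the value of $u_i$ on $\pd\Omega_i$. Property~(a) is clear. The two powers of $\ep$ have been matched so that, for every smooth~$\vp$,
\[
\int\langle\nabla v_i,\nabla\vp\rangle_g\,dv_g=\ep^{n-2}\int\mathbf A\nabla u_i\cdot\nabla\vp\,dx\,.
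\]
Define $V$ by $Vv_i\,dv_g=\ep^{n-2}F_i\,dx$ in $\Omega_i$, and let $V=0$ outside~$\Omega$. When we subtract the equations of $u_i$ and $u_j$ with $i,j\in I_l$, the measure $\mu$ cancels and we obtain~(b). Finally, $v_i\geq U$ in $\Omega_i$, so $V=O(\ep^{n-2})$, while the metric of~$\Omega_i$ does not depend on~$\ep$. Hence (c) holds for small~$\ep$.

\subsection*{Step 2: A H\"older continuous model}
Suppose now that $N=2k-2$, so that each $I_l$ has two elements. We show that (a)--(c) can then be achieved with a metric of class $C^\alpha$ for all $\alpha<1$. We need a version of Miller's example with information on its sign, which is proved in Section~\ref{S.Miller}.

\begin{proposition}\label{P.Miller}
On $\TT^2\times[0,\infty)$, with coordinates $(x,y,t)$, there are a symmetric positive definite $2\times2$ matrix field~$A$, of class $C^\alpha$ for all $\alpha<1$, and a $C^1$ weak solution of
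\begin{equation}\label{E.Miller}
\pd_t^2\phi+\Div_{x,y}(A\nabla_{x,y}\phi)=0
\end{equation}
such that:
\begin{enumerate}
\item Near $t=0$ one has $A=I$ and $\phi=e^{-t}\cos x$. For $t$ larger than some~$t_*$ one has $A=I$ and $\phi=0$.
\item Every point of $\{\phi>0\}$ can be joined to $\{t=0\}$ within $\{\phi>0\}$, and likewise for $\{\phi<0\}$.
\end{enumerate}
\end{proposition}

Take the flat cylinder $[-R,R]\times\TT$, with coordinates $(s,\theta)$ and $R>2$. Close it up to a smooth sphere with two copies of a fixed cap $\mathcal C$ that is cylindrical near its boundary. Fix a smooth function $w\geq0$ on~$\mathcal C$ that equals the distance to $\pd\mathcal C$ near $\pd\mathcal C$. Set
\[
\phi:=s,\quad V:=0\quad\text{on the cylinder},\qquad
\phi:=\pm(R+w),\quad V:=-\frac{\Delta w}{R+w}\quad\text{on the caps}.
\]
Then $\Delta\phi+V\phi=0$ and $V=O(1/R)$. Taking $R$ large plays the role of the thin cross section in~\cite{EPP}.

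Remove the point $s=\theta=0$, and introduce coordinates around it by $s+i\theta=e^{-t+ix}$. In these coordinates $\phi=e^{-t}\cos x$. Change the metric conformally in $\{s^2+\theta^2<4\}$ so that it becomes $dt^2+dx^2$ on a neighborhood of $\{t\geq0\}$. As we are on a surface, $\phi$ remains harmonic there.

Now multiply the surface by the flat torus $\TT^{n-2}$, and call $y$ the first coordinate of the torus. On $\{t\geq0\}$, replace $\phi$ by the function of Proposition~\ref{P.Miller} and the metric by~\eqref{E.metric}, where $\mathbf A$ equals $A$ in the variables $(x,y)$ and the identity in the others. We obtain a compactly supported solution of $\Delta\phi+V\phi=0$ on a manifold diffeomorphic to $\RR^2\times\TT^{n-2}$. The sets $\{\phi>0\}$ and $\{\phi<0\}$ are connected. Indeed, their parts outside $\{t>0\}$ are connected, and the rest is joined to these parts by Proposition~\ref{P.Miller}.

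Embed a copy of this manifold in each $B_l$, and glue its metric to a smooth metric on~$\cM$ in the region $t>t_*+1$. For $I_l=\{i,j\}$, let $v_i$ and $v_j$ be the positive and negative parts of~$\phi$, and let $\Omega_i$ and $\Omega_j$ be the two copies of $\mathcal C\times\TT^{n-2}$. Then (a) and (b) hold, and so does (c) if $R$ is large.

\subsection*{Step 3: Counting the nonpositive eigenvalues}
Let $\cH$ be $H^1_0(\cM)$ in the Dirichlet case and $H^1(\cM)$ otherwise. Consider on~$\cH$ the form
\[
q(w):=\int_\cM\big(|\nabla w|_g^2-Vw^2\big)\,dv_g\,.
\]

\begin{proposition}\label{P.index}
If (a)--(c) hold, then $q$ has exactly $k-1$ negative eigenvalues, and its null space is
\[
\mathcal N:=\Big\{\sum_ic_iv_i:\ \sum_{i\in I_l}c_i=0\text{ for all }l\Big\}\,.
\]
\end{proposition}

\begin{proof}
Suppose that $w\in\cH$ has zero mean on each~$\Omega_i$. By (c) and the Poincar\'e inequality on~$\Omega_i$, we have $q(w)\geq c\int_\cM|\nabla w|_g^2\,dv_g$ with $c>0$, and this is positive unless $w=0$. Hence $q$ has at most $N$ nonpositive eigenvalues. By~(b), the null space contains $\mathcal N$, which has dimension $N-k+1$. So it suffices to find $k-1$ negative directions.

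Take $i\neq j$ in $I_l$. Testing (b) against $v_i$ and using (a), we get $q(v_i)=0$. If $q$ were nonnegative on $H^1_0(B_l)$, then $v_i$ would minimize it and would solve $(\Delta_g+V)v_i=0$ in~$B_l$. This contradicts the Harnack inequality, since $v_i$ is nonnegative, nonzero and compactly supported. Thus $q$ takes a negative value on each $H^1_0(B_l)$, and the balls are disjoint.
\end{proof}

\subsection*{Step 4: Absorbing the potential in a conformal factor}
Let $p:=\frac{n+2}{n-2}$. We claim that there is a continuous positive function $h\in H^1(\cM)$ that solves
\begin{equation}\label{E.h}
-\Delta_gh-Vh+h^p=0
\end{equation}
weakly, with Neumann conditions if there is a boundary.

By Step~3, the lowest eigenvalue of $q$ on $H^1(\cM)$ is a negative number $-\gamma$. Its eigenfunction $\psi$ can be taken continuous and positive on~$\cM$. For small $\delta>0$, the function $\delta\psi$ is a subsolution of~\eqref{E.h}, because the left-hand side equals $\delta\psi\,((\delta\psi)^{p-1}-\gamma)$. Any large constant is a supersolution. Monotone iteration gives a solution between the two, which is continuous by elliptic regularity.

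Set $\tilde g:=h^{4/(n-2)}g$. For bounded $w\in\cH$ we have
\[
h^2|\nabla(w/h)|_g^2=|\nabla w|_g^2-\langle\nabla h,\nabla(w^2/h)\rangle_g\,.
\]
Testing \eqref{E.h} against $w^2/h$, we therefore obtain
\begin{equation}\label{E.transform}
\int_\cM\big(|\nabla(w/h)|_{\tilde g}^2-(w/h)^2\big)\,dv_{\tilde g}=q(w)\,.
\end{equation}
The map $w\mapsto w/h$ is a bijection of $\cH\cap L^\infty$, and \eqref{E.transform} shows that it changes $H^1$ norms by at most a constant factor. So it extends to an isomorphism of~$\cH$, and \eqref{E.transform} holds for all $w\in\cH$.

\subsection*{Step 5: Conclusion of the proof}
By \eqref{E.transform} and Proposition~\ref{P.index}, the Laplacian of $\tilde g$ has exactly $k-1$ eigenvalues below~$1$, and the eigenspace of $\lambda_k=1$ is $h^{-1}\mathcal N$. Since each $I_l$ has at least two elements, there is an element $\sum_ic_iv_i$ of $\mathcal N$ with all $c_i\neq0$. By~(a), the nodal domains of the corresponding eigenfunction are the $N$ sets $\{v_i>0\}$.

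With the metric of Step~1, this proves Theorem~\ref{T.bounded}. With the metric of Step~2, the function $h$ is of class $C^1$ by Schauder theory \cite[Section~8.11]{GT}. Then $\tilde g$ is of class $C^\alpha$ for all $\alpha<1$, and Theorem~\ref{T.Holder} follows.

\section{Proof of Theorem~\ref{T.lakes}}\label{S.lakes}

Each $D_i$ will be a system of tunnels in a sponge of Menger type, and $\mu$ will be the uniform measure on the sponge. At each stage we dig a tunnel of every color into every remaining cube. We then exhaust $D_i$ by layers of bounded geometry and write down $u_i$ and its flux on each layer.

Fix an integer $b\geq4N+8$ so large that
\[
(b-4N-6)^3\geq3Nb\qquad\text{and}\qquad P:=b^3-3Nb>b^2\,,
\]
and set $r_m:=b^{-m}$. The constants $c,C$ below depend only on $N$ and~$b$.

\subsection*{The tunnels}
An \emph{$m$-cube} is a closed cube of the grid $r_m\ZZ^3$. Two $m$-cubes are \emph{adjacent} if they share a face, and a family of cubes is \emph{connected} if its adjacency graph is.

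Label the $(m+1)$-cubes inside an $m$-cube $Q$ by $\{1,\dots,b\}^3$, in increasing order of the coordinates. For $1\leq i\leq N$, the \emph{$i$-hub} of~$Q$ is the cube labelled $(4i,4i,4i)$. The \emph{$i$-arms} are the six straight rows of $(m+1)$-cubes that lead from the $i$-hub to the faces of~$Q$. The \emph{reservoir} is the block with labels in $\{4N+4,\dots,b-3\}^3$. Every cube of the $i$-hub or of an $i$-arm has at least two labels equal to~$4i$. Hence these $N$ crosses and the reservoir are separated from one another by at least three layers of cubes.

We construct inductively a family $\cQ_m$ of $P^m$ $m$-cubes, called \emph{cells}, and disjoint sets $E^m_1,\dots,E^m_N$, which are unions of $m$-cubes that are not cells. The faces of $m$-cubes that lie on $\Sigma^m_i:=\pd E^m_i$ are the \emph{$i$-walls}. We start with $\cQ_0:=\{[0,1]^3\}$ and $E_i^0:=\emptyset$.

In each cell $Q\in\cQ_m$ we will choose a set $Y_i(Q)$, consisting of the $i$-hub and some of the $i$-arms, and put
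\[
E_i^{m+1}:=E_i^m\cup\bigcup_{Q\in\cQ_m}Y_i(Q)\,.
\]
Call an $(m+1)$-cube of $Q$ \emph{permitted} if it lies in no $Y_i(Q)$, and \emph{compulsory} if moreover it is not in the reservoir. Both families are connected, because a path of cubes can be led around each of these well separated obstacles. There are at least $P$ permitted cubes and at most $P$ compulsory ones. Adding cubes one at a time, we can therefore choose a connected family of exactly $P$ permitted cubes that includes all the compulsory ones. These are the \emph{children} of~$Q$, and $\cQ_{m+1}$ is the family of all children.

It remains to choose the arms. For $m=0$ we take none. For $m\geq1$, fix~$i$ and call a cell a \emph{root} if one of its faces is an $i$-wall. By Lemma~\ref{L.walls} below, every family of siblings contains a root. Each root selects one of its $i$-walls as its \emph{exit}. Every other cell selects as its exit a face shared with a sibling that is closer to the roots, in the adjacency graph of the siblings. This divides $\cQ_m$ into \emph{trees}, each made of at most $P$ siblings and containing exactly one root. We include in $Y_i(Q)$ the $i$-arms of $Q$ that end on an exit.

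Let $T_R$ be the union of the sets $Y_i(Q)$ over the cells of the tree with root~$R$. It is a thickened tree. It meets $E_i^m$ in a single square inside the exit of~$R$, which we call its \emph{base}. It meets neither the other thickened trees nor $E^m_j$ for $j\neq i$. Note that
\begin{equation}\label{E.ends}
\begin{gathered}
Y_i(Q)\text{ touches }\pd Q\text{ only at the ends of its arms,}\\
\text{and the cube beyond each end lies in }E_i^{m+1}.
\end{gathered}
\end{equation}

Finally, we define a function $\sigma_i$ on $\bigcup_mr_m\ZZ$. If $x=lr_m$ with $m\geq1$ and $l\in\ZZ$ not divisible by~$b$, let $\sigma_i(x):=1$ when $l\equiv4i$ and $\sigma_i(x):=-1$ when $l\equiv4i-1$ modulo~$b$. In all other cases let $\sigma_i(x):=0$.

\begin{lemma}\label{L.walls}
For all $m\geq1$ and all $i$:
\begin{enumerate}
\item Every $i$-wall is a face of a cell of $\cQ_m$, and every family of siblings in $\cQ_m$ contains a root.
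\item No cell has two opposite faces that are both $i$-walls.
\item An $i$-wall lying in the plane $\{x_j=x\}$ has outer normal $\sigma_i(x)e_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We pass from $m\geq0$ to $m+1$.

(1) Let $K\subset E_i^{m+1}$ and $K'\not\subset E_i^{m+1}$ be adjacent $(m+1)$-cubes. If $K\subset Y_i(Q)$, then $K'\subset Q$ by~\eqref{E.ends}, and $K'$ is compulsory because the obstacles are separated. In particular, $Q$ has a child that is a root. If $K\subset E_i^m$, then $K'$ lies in a cell $Q$ by induction. It touches $\pd Q$, so it is not in the reservoir. It is not the end of an arm of $Y_j(Q)$ with $j\neq i$, since then $K$ would lie in $E_j^{m+1}$. So again $K'$ is compulsory.

(2) Suppose that both neighbors of a child $Q'$ of $Q$ in the direction $e_j$ lie in $E_i^{m+1}$. Since $4\leq4i\leq b-8$, one of them lies in $Q$ and has $j$-th label different from~$4i$. It then belongs to an arm of $Y_i(Q)$ parallel to~$e_j$. So $Q'$ belongs to the same arm or is the hub, which is absurd.

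(3) A wall of $E_i^{m+1}$ is either part of a wall of $E_i^m$ or a face of a cube of some~$Y_i(Q)$. In the second case, by~\eqref{E.ends}, it is a face of the hub or a lateral face of an arm. These have the stated normals.
\end{proof}

Since every cell has $P$ children, the normalized Lebesgue measures on the sets $\bigcup\cQ_m$ converge weakly to a probability measure~$\mu$, supported in their intersection. This measure does not depend on~$i$. From now on we fix~$i$ and drop it from the notation.

\subsection*{The flux through the walls}
Let $m\geq1$. For a root $R\in\cQ_m$, let $S_R$ be the union of its walls. By Lemma~\ref{L.walls}, the sets $S_R$ tile $\Sigma^m$, and each consists of at most three squares, any two of which share an edge. Let $\rho_m$ be the measure on $\Sigma^m$ that has constant density on each $S_R$ and satisfies
\[
\rho_m(S_R)=P^{-m}\cdot(\text{number of cells in the tree of }R)\,.
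\]
Its density lies between $ca_m$ and $Ca_m$, where
\[
a_m:=P^{-m}r_m^{-2}=(b^2/P)^m\leq1\,.
\]
Each cell contributes a mass $P^{-m}$ to $\rho_m$, placed inside its parent. Hence $\rho_m\to\mu$ weakly.

Next we compare $\Sigma^m$ with $\Sigma^{m+1}$. If two piecewise linear $3$-balls meet exactly in a disk of their boundaries, there is a piecewise linear homeomorphism from the first onto their union that fixes its boundary outside the disk \cite[Chapter~3]{RS}. Applying this one cube at a time, we see that $T_R$ is a ball. Let $K_R\subset E^m$ be the $(m+1)$-cube on the other side of its base. Applying the same fact once more, we get a piecewise linear homeomorphism $K_R\to K_R\cup T_R$ that fixes the five other faces of~$K_R$.

Up to translation and scaling, $K_R\cup T_R$ has only finitely many possible shapes, and we fix one homeomorphism for each shape. Extending by the identity, we obtain a piecewise linear homeomorphism
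\[
H_m:E^m\to E^{m+1},\qquad |DH_m|+|(DH_m)^{-1}|\leq C\,.
\]

\begin{lemma}\label{L.balance}
For every root $R\in\cQ_m$, we have $\rho_{m+1}(H_m(S_R))=\rho_m(S_R)$.
\end{lemma}

\begin{proof}
The set $H_m(S_R)$ is obtained from $S_R$ by replacing the base of $T_R$ with the rest of $\pd T_R$. Let $Q$ be a cell of the tree of~$R$, and let $R'$ be a child of $Q$ that is a root. By~\eqref{E.ends}, each wall of $R'$ is either a face of a cube of $Y(Q)$ or part of a wall of~$Q$, and in the second case $Q=R$. Thus $S_{R'}\subset H_m(S_R)$.

Since the sets $H_m(S_R)$ tile $\Sigma^{m+1}$, each of them is exactly the union of these~$S_{R'}$. The trees of the roots $R'\subset Q$ make up the $P$ children of~$Q$. So each cell $Q$ of the tree of $R$ contributes $P\cdot P^{-m-1}$ to $\rho_{m+1}(H_m(S_R))$.
\end{proof}

\subsection*{The layers}
Let $\sigma^m$ be the piecewise linear interpolant of $\sigma|_{r_m\ZZ}$. For $0<s\leq s_m:=r_m/4$, set
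\[
\Theta^m_s(x):=x-s\big(\sigma^m(x_1),\sigma^m(x_2),\sigma^m(x_3)\big)\,,\qquad\Theta^m:=\Theta^m_{s_m}\,.
\]
This is a product of three increasing maps with slopes in $[\frac12,\frac32]$. By Lemmas~\ref{L.walls} and~\ref{L.parallel}, $\Theta_s^m(\Sigma^m)$ is the set of points of $E^m$ whose distance to $\Sigma^m$ in the maximum norm equals~$s$, and $\Theta^m_s(E^m)$ is the set where this distance is at least~$s$. Put
\[
G^m:=\Theta^m(E^m)\,.
\]

The product maps $\Theta^m_{s_{m+1}}$ and $\Theta^{m+1}$ agree on $r_m\ZZ^3$, so
\begin{equation}\label{E.same}
\text{each $m$-cube, and each of its faces, has the same image under both.}
\end{equation}
Hence $\Phi_m:=\Theta^{m+1}\circ H_m\circ(\Theta^{m+1})^{-1}$ is a homeomorphism from $\Theta^m_{s_{m+1}}(E^m)$ onto $G^{m+1}$. It is the identity near $G^m$, because the boxes $\Theta^{m+1}(K_R)$ lie within distance $r_{m+1}+s_{m+1}<s_m$ of~$\Sigma^m$. In particular, $G^m$ lies in the interior of~$G^{m+1}$.

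Let $\Lambda^m$ be the closure of $G^{m+1}\setminus G^m$, and let $s(\tau)$ be the affine function with $s(0)=s_m$ and $s(r_m)=s_{m+1}$. Then
\[
\Psi_m:\Sigma^m\times[0,r_m]\to\Lambda^m,\qquad\Psi_m(x,\tau):=\Phi_m\big(\Theta^m_{s(\tau)}(x)\big)\,,
\]
is a piecewise smooth homeomorphism. On the prism over a wall, the differential of $(x,\tau)\mapsto\Theta^m_{s(\tau)}(x)$ is triangular, with bounded entries and with diagonal bounded away from zero. Therefore
\begin{equation}\label{E.DPsi}
|D\Psi_m|+|(D\Psi_m)^{-1}|\leq C\quad\text{a.e.}
\end{equation}
At the two ends of the layer we have
\[
\Psi_m(x,0)=\Theta^m(x)\,,\qquad\Psi_m(\pi_m(y),r_m)=\Theta^{m+1}(y)\,,
\]
where $\pi_m:=(\Theta^m_{s_{m+1}})^{-1}\circ\Theta^{m+1}\circ H_m^{-1}$ maps $\Sigma^{m+1}$ onto~$\Sigma^m$. By~\eqref{E.same}, $\pi_m$ maps $H_m(S_R)$ onto~$S_R$.

\subsection*{The function and its flux}
Let $f_0$ and $f_1$ be the densities on $\Sigma^m$ of $\rho_m$ and of $(\pi_m)_*\rho_{m+1}$. Both lie between $ca_m$ and $Ca_m$, and by Lemma~\ref{L.balance} they have the same integral over each~$S_R$. Lemma~\ref{L.div}, applied on each $S_R$, gives a tangent field $X$ on $\Sigma^m$ with
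\[
\Div X=(f_0-f_1)/r_m\,,\qquad|X|\leq Ca_m\,.
\]
The field
\[
\tilde J:=\Big(X,\ \big(1-\tfrac\tau{r_m}\big)f_0+\tfrac\tau{r_m}f_1\Big)
\]
on $\Sigma^m\times[0,r_m]$ is then divergence free. With $U_m:=a_mr_m=(b/P)^m$, we define $J$ and $u$ on $\Lambda^m$ by
\[
J\circ\Psi_m:=\frac{D\Psi_m\,\tilde J}{|\det D\Psi_m|}\,,\qquad
u\circ\Psi_m:=U_m-(U_m-U_{m+1})\frac\tau{r_m}\,.
\]
By~\eqref{E.DPsi}, almost everywhere in $\Lambda^m$,
\begin{equation}\label{E.cone}
|J|+|\nabla u|\leq Ca_m\,,\qquad-J\cdot\nabla u\geq ca_m^2\,.
\end{equation}
Changing variables and integrating by parts, we find that every smooth $\vp$ satisfies
\begin{equation}\label{E.layer}
\int_{\Lambda^m}J\cdot\nabla\vp\,dx=\int\vp\circ\Theta^{m+1}\,d\rho_{m+1}-\int\vp\circ\Theta^m\,d\rho_m\,.
\end{equation}

The innermost set $\Omega:=G^1$ is a cube, and $\Theta^1_*\rho_1$ has constant positive density on each of its faces. Take coordinates centered at this cube, so that $\Omega=\{|x|_\infty\leq s_1\}$. In~$\Omega$, set
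\[
u:=U_1+s_1^2-|x|_\infty^2\,,\qquad J:=\beta(x)\,x\,.
\]
Here $\beta$ is constant on the pyramid over each face, and is chosen so that $\beta s_1$ is the density on that face. The field $J$ is tangent to the sides of the pyramids. Hence, with $F:=3\beta\,\mathbf 1_\Omega$,
\begin{equation}\label{E.seed}
\int_\Omega J\cdot\nabla\vp\,dx=\int\vp\circ\Theta^1\,d\rho_1-\int F\vp\,dx\,.
\end{equation}
Moreover, \eqref{E.cone} holds in $\Omega$ with $|x|_\infty$ in place of~$a_m$.

The set $D:=\bigcup_mG^m$ is open, connected and disjoint from the support of~$\mu$. Extend $u$ and $J$ by zero outside~$D$. The functions $(u-U_m)_+$ are uniformly Lipschitz by~\eqref{E.cone}, so their limit $u$ is Lipschitz, and $\{u>0\}=D$. The field $J$ is bounded. Adding \eqref{E.seed} and \eqref{E.layer} over all~$m$, and using that $\rho_m\to\mu$, we obtain
\begin{equation}\label{E.divJ}
\Div J=F-\mu\quad\text{in }\RR^3\,.
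\end{equation}

We now restore the index~$i$. The domains $D_i\subset\bigcup_mE_i^m$ are pairwise disjoint. Set $A:=I$ outside their union, and in $D_i$ set
\[
A:=\frac{J_i\otimes J_i}{-J_i\cdot\nabla u_i}+I-\frac{\nabla u_i\otimes\nabla u_i}{|\nabla u_i|^2}\,.
\]
Then $A\nabla u_i=-J_i$ almost everywhere in~$\RR^3$. The matrix $A$ is symmetric and positive definite, and it does not change when $J_i$ and $\nabla u_i$ are multiplied by a common factor. By~\eqref{E.cone}, after such a rescaling the pair $(J_i,\nabla u_i)$ ranges over a compact set on which $J_i\cdot\nabla u_i<0$. So $A$ is uniformly elliptic. In view of~\eqref{E.divJ}, Theorem~\ref{T.lakes} is proved, with $U=U_1$.

\begin{remark}\label{R.Tsirelson}
Let $\omega_i^x$ be the elliptic measure of $D_i$ with pole~$x$. Given a smooth~$\vp$, the function $w(x):=\int\vp\,d\omega_i^x$ solves $\Div(A\nabla w)=0$ in $D_i$, and $w-\vp\in H_0^1(D_i)$. Since $u_i\in H^1_0(D_i)$,
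\[
\int F_i\vp\,dx-\int\vp\,d\mu=\int A\nabla u_i\cdot\nabla(\vp-w)\,dx=\int F_i(\vp-w)\,dx\,.
\]
Thus $\mu=\int F_i(x)\,\omega_i^x\,dx$. By the Harnack inequality, $C^{-1}\mu\leq\omega_i^x\leq C\mu$ for every $i$ and every $x\in\Omega_i$.
\end{remark}

\section{Proof of Proposition~\ref{P.Miller}}\label{S.Miller}

We follow the scheme of \cite{Miller,Man}, in which the solution is handed over from one Fourier mode to the next infinitely many times in a finite interval. We give the details because we need the explicit form of the solution.

Let us describe one step. Take positive integers $\kappa<\kappa'$ and a length $\ell\geq1/\kappa$, and write
\[
\delta:=(\kappa'-\kappa)/\kappa\,,\qquad L:=(\kappa'-\kappa)\ell\,.
\]
Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,\frac14]$ and $1$ on $[\frac34,\infty)$. For $0\leq t\leq3\ell$, with $\tau:=t/\ell$, set
\begin{gather}
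\phi:=f_1(t)\cos\kappa x+f_2(t)\cos\kappa'y\,,\label{E.form}\\
f_1:=\big(1-\chi(\tau-2)\big)e^{-\kappa t-5L\chi(\tau-1)}\,,\qquad f_2:=\chi(\tau)\,e^{-\kappa't-L}\,.\notag
\end{gather}
Thus $\phi=e^{-\kappa t}\cos\kappa x$ near $t=0$, and $\phi=e^{-L-\kappa't}\cos\kappa'y$ near $t=3\ell$.

On the middle third of the interval, \eqref{E.Miller} holds with $A:=\diag(a,1)$, where
\[
a:=\frac{f_1''}{\kappa^2f_1}=\big(1+5\delta\chi'(\tau-1)\big)^2-\frac{5\delta}{\kappa\ell}\chi''(\tau-1)\,.
\]

On the first third, the first summand of \eqref{E.form} is harmonic, and the second leaves an error $(f_2''-\kappa'^2f_2)\cos\kappa'y$. To absorb it we use the symmetric matrix
\[
M_s(X,Y):=\begin{pmatrix}2s\sin^2Y-\cos X\cos Y&-2\sin X\sin Y\\-2\sin X\sin Y&0\end{pmatrix}.
\]
It satisfies
\[
M_s\nabla(\cos X+s\cos Y)=(\sin X\cos X\cos Y,\ 2\sin^2X\sin Y)\,,
\]
and the divergence of this field is $\cos Y$. Hence \eqref{E.Miller} holds on the first third with
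\[
A:=I-\frac{f_2''-\kappa'^2f_2}{f_1}\,\Gamma\,M_{f_2/f_1}(\kappa x,\kappa'y)\,\Gamma\,,\qquad\Gamma:=\diag(1/\kappa,1/\kappa')\,.
\]
On the last third we use the same formula with the roles of the two summands exchanged.

On each of the outer thirds, the summand being cut off has an exponential factor that is at most $e^{-L}$ times that of the other. Since $\kappa\ell\geq1$, it follows that there
\[
|A-I|\leq C(\kappa'/\kappa)^2e^{-L}\,,\qquad|\nabla A|\leq C\kappa'(\kappa'/\kappa)^2e^{-L}\,,
\]
with an absolute constant~$C$. Also, $A=I$ near $t=0,\ell,2\ell,3\ell$, so $A$ is smooth. Two consequences follow. For fixed $\kappa$ and $\kappa'$, the matrix $A$ is positive definite if $\ell$ is large. And if $\kappa'\leq2\kappa$, then on the whole step
\begin{equation}\label{E.step}
|A-I|\leq C(\delta+e^{-L})\,,\qquad|\nabla A|\leq C(\delta/\ell+\kappa e^{-L})\,.
\end{equation}

Now fix a large integer $j_0$. We begin with one long step from $\kappa=1$ to $\kappa'=j_0^4$. Then, for each $j\geq j_0$, we append a step with
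\[
\kappa=j^4,\qquad\kappa'=(j+1)^4,\qquad\ell=(j\log^2j)^{-1}\,.
\]
Each time we exchange $x$ and $y$, and multiply $\phi$ by the constant that makes it match the previous step. The total length $t_*$ is finite, and for $t\geq t_*$ we set $A:=I$ and $\phi:=0$.

In the $j$-th step, $\delta\leq C/j$ and $L\geq j^2/\log^2j$. So \eqref{E.step} gives $|A-I|\leq C/j$ and $|\nabla A|\leq C\log^2j$. Thus $A$ is positive definite if $j_0$ is large, and its $C^\alpha$ seminorm on the $j$-th step is at most $Cj^{\alpha-1}\log^{2\alpha}j$. This is bounded in $j$ for each $\alpha<1$. As $A=I$ at the ends of every step, $A$ is globally of class~$C^\alpha$.

Each step multiplies the amplitude by a factor smaller than $e^{-L}$, while a derivative costs at most a factor $Cj^4$. Hence $\phi$ and $\nabla\phi$ tend to zero as $t\to t_*$. So $\phi$ is of class $C^1$ and solves \eqref{E.Miller} weakly across $t=t_*$.

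It remains to prove~(2). In every step, $\phi$ has the form \eqref{E.form} up to a positive factor and an exchange of $x$ and~$y$, with $f_1,f_2\geq0$ and $f_1+f_2>0$. Start from a point where $\phi>0$. Move $x$ to the nearest maximum of $\cos\kappa x$, and then move $y$ to the nearest maximum of $\cos\kappa'y$. Along this path $\phi$ does not decrease. We have reached a line parallel to the $t$-axis on which $\phi=f_1+f_2>0$, and we follow it back to the beginning of the step. After finitely many repetitions we arrive at $t=0$. The same argument with minima applies to $\{\phi<0\}$.

\appendix

\section{Parallel sets and the divergence equation}\label{A.lemmas}

Here we prove the two elementary facts used in Section~\ref{S.lakes}.

\begin{lemma}\label{L.parallel}
Let $E$ be a finite union of cubes of the grid $r\ZZ^3$. Suppose that there is a function $\sigma:r\ZZ\to\{-1,0,1\}$ such that every boundary square of $E$ in a plane $\{x_j=x\}$ has outer normal $\sigma(x)e_j$. Extend $\sigma$ piecewise linearly, and set $\Theta_s(x):=x-s(\sigma(x_1),\sigma(x_2),\sigma(x_3))$. Let $d$ denote the distance to $\RR^3\setminus E$ in the maximum norm. Then, for $0<s\leq r/4$,
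\[
\Theta_s(E)=\{d\geq s\}\,,\qquad\Theta_s(\pd E)=\{d=s\}\,.
\]
\end{lemma}

\begin{proof}
Given $x$, take a grid point $p$ with $|x-p|_\infty\leq r/2$, and write $\xi:=(\sigma(p_1),\sigma(p_2),\sigma(p_3))$. At distance less than $r$ from~$p$, the set $E$ coincides with a union $O$ of closed octants with apex~$p$. By hypothesis, $O$ is stable under translations in the direction $-\xi_je_j$, and in both directions $\pm e_j$ if $\xi_j=0$. So the cube $x+[-s,s]^3$ lies in $E$ if and only if $x+s\xi\in O$.

On the other hand, $\Theta_s$ is a product of increasing maps, moves points by at most~$s$, and sends $p$ to $p-s\xi$. So $x\in\Theta_s(E)$ if and only if $x+s\xi\in O$ as well. This proves the first identity. The second follows by taking boundaries, since $d$ has no positive local minima.
\end{proof}

\begin{lemma}\label{L.div}
Let $S$ be a union of at most three pairwise adjacent faces of a cube of side~$r$, and let $f\in L^\infty(S)$ have zero integral. There is a tangent field $X$ with $\|X\|_\infty\leq Cr\|f\|_\infty$ such that $\int_SX\cdot\nabla\vp=-\int_Sf\vp$ for all Lipschitz~$\vp$.
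\end{lemma}

\begin{proof}
On a rectangle $[0,l_1]\times[0,l_2]$, let $\bar f(x_2)$ be the mean of $f(\cdot,x_2)$. The field
\[
X:=\Big(\int_0^{x_1}\big(f(t,x_2)-\bar f(x_2)\big)\,dt,\ \int_0^{x_2}\bar f(t)\,dt\Big)
\]
has divergence $f$ and zero normal component on the boundary. This covers one face, and also two faces, which unfold to a rectangle. For three faces, write $f$ as a sum of two functions bounded by $C\|f\|_\infty$, each with zero integral and supported on two faces.
\end{proof}

\section{Upper bounds for the nodal count}\label{A.upper}

We recall the known arguments for \eqref{E.weak} and \eqref{E.Ale}, to show that they apply in our setting. They are not used in the proofs above.

Let $u$ be an eigenfunction of $\lambda_k>\lambda_{k-1}$, and let $D_1,\dots,D_\nu$ be distinct nodal domains of~$u$. Every nonzero combination $\sum_ic_iu\mathbf 1_{D_i}$ has Rayleigh quotient~$\lambda_k$. The combinations orthogonal to the first $k-1$ eigenfunctions are therefore eigenfunctions of~$\lambda_k$, and they form a space $W$ of dimension at least $\nu-k+1$. This gives~\eqref{E.weak}.

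Suppose now that the metric is H\"older continuous, so that the eigenfunctions are $C^1$ in the interior, and let $D_1,\dots,D_\nu$ be all the nodal domains. Since $u$ changes sign, each $D_i$ contains a coordinate ball that touches $\pd D_i$ at an interior point of~$\cM$. There $\nabla u\neq0$, by the boundary point lemma for H\"older coefficients~\cite{AN}. Near this point the nodal set is a hypersurface that separates $D_i$ from another domain~$D_j$, and every element of $W$ must have $c_i=c_j$. As each index is tied to at least one other, $\nu-k+1\leq\dim W\leq\nu/2$. This is~\eqref{E.Ale}.

\begin{thebibliography}{99}

\bibitem{Ale} G. Alessandrini, On Courant's nodal domain theorem, Forum Math. 10 (1998), 521--532.

\bibitem{AN} D. Apushkinskaya and A. Nazarov, On the boundary point principle for divergence-type equations, Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl. 30 (2019).

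\bibitem{AKS} N. Aronszajn, A. Krzywicki and J. Szarski, A unique continuation theorem for exterior differential forms on Riemannian manifolds, Ark. Mat. 4 (1962), 417--453.

\bibitem{Bob} V. Bobkov, On Pleijel-type nodal domain bounds for the $p$-Laplacian, arXiv:2606.31305.

\bibitem{CdV} Y. Colin de Verdi\`ere, Sur la multiplicit\'e de la premi\`ere valeur propre non nulle du laplacien, Comment. Math. Helv. 61 (1986), 254--270.

\bibitem{CH} R. Courant and D. Hilbert, \emph{Methods of mathematical physics}, Vol.~I, Interscience, 1953.

\bibitem{DM} G. David and S. Mayboroda, Good elliptic operators on Cantor sets, Adv. Math. 383 (2021).

\bibitem{DGLS} E. B. Davies, G. Gladwell, J. Leydold and P. Stadler, Discrete nodal domain theorems, Linear Algebra Appl. 336 (2001), 51--60.

\bibitem{DR} P. Dr\'abek and S. Robinson, On the generalization of the Courant nodal domain theorem, J. Differential Equations 181 (2002), 58--71.

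\bibitem{DP} D. Drasin and P. Pankka, Sharpness of Rickman's Picard theorem in all dimensions, Acta Math. 214 (2015), 209--306.

\bibitem{EPS} A. Enciso and D. Peralta-Salas, Eigenfunctions with prescribed nodal sets, J. Differential Geom. 101 (2015), 197--211.

\bibitem{EPP} A. Enciso, A. Pistoia and L. Provenzano, Nonexistence of Courant-type nodal domain bounds for eigenfunctions of the Dirichlet-to-Neumann operator, arXiv:2404.07138.

\bibitem{EL} A. Eremenko and J. Lewis, Uniform limits of certain $A$-harmonic functions with applications to quasiregular mappings, Ann. Acad. Sci. Fenn. Ser. A I Math. 16 (1991), 361--375.

\bibitem{EsL} S. Eswarathasan and C. Letrouit, Nodal sets of eigenfunctions of sub-Laplacians, Int. Math. Res. Not. (2023).

\bibitem{Fil} N. Filonov, Second-order elliptic equation of divergence form having a compactly supported solution, J. Math. Sci. 106 (2001), 3078--3086.

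\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{KS} M. Keller and M. Schwarz, Courant's nodal domain theorem for positivity preserving forms, J. Spectr. Theory 10 (2020).

\bibitem{Man} N. Mandache, On a counterexample concerning unique continuation for elliptic equations in divergence form, Math. Phys. Anal. Geom. 1 (1998), 273--292.

\bibitem{Miller} K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients, Arch. Rational Mech. Anal. 54 (1974), 105--117.

\bibitem{Plis} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, Bull. Acad. Polon. Sci. 11 (1963), 95--100.

\bibitem{Rick} S. Rickman, The analogue of Picard's theorem for quasiregular mappings in dimension three, Acta Math. 154 (1985), 195--242.

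\bibitem{RS} C. Rourke and B. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem{TV} X. Tolsa and A. Volberg, On Tsirelson's theorem about triple points for harmonic measure, Int. Math. Res. Not. (2018).

\bibitem{Tsi} B. Tsirelson, Triple points: from non-Brownian filtrations to harmonic measures, Geom. Funct. Anal. 7 (1997), 1096--1142.

\end{thebibliography}

\end{document}
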